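\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\frq}{\mathfrak{q}}
\newcommand{\frf}{\mathfrak{f}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\N}{N}

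\begin{document}

\title[The weak Leopoldt conjecture for almost all twists]{Cup products in
Iwasawa cohomology and the weak Leopoldt conjecture for almost all twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be any $p$-adic Galois representation of a number field (totally
imaginary if $p=2$) which is ramified at finitely many places. We prove the weak
Leopoldt conjecture for $V\otimes\chi$ for a set of density one of characters
$\chi$ of order $p^r$, as soon as $r$ exceeds an explicit bound. No hypothesis on
the origin or on the image of $V$ is needed, and one set of characters serves for
all tensor constructions on $V$. It follows that for every smooth projective
variety $X$, Jannsen's vanishing conjecture holds for all powers of $X$, in all
degrees and for all Tate twists, after twisting by a single character of finite
order. We also obtain the torsion conjectures of Mazur and Greenberg for almost
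all twists of ordinary representations with absolutely irreducible reduction.
The proofs rest on a computation of the poles of a cup product in Iwasawa
cohomology modulo $p$.
\end{abstract}

\maketitle

\section*{Introduction}

This paper has two aims. The first is to prove the weak Leopoldt conjecture for
almost all twists of an arbitrary $p$-adic Galois representation by characters of
a fixed $p$-power order. The second is to deduce a twisted form of Jannsen's
conjecture for all smooth projective varieties.

In \cite{Ki2}, Kings obtains the \'etale Eisenstein classes by specializing a
class in Iwasawa cohomology. To apply such classes to the Tamagawa number
conjecture \cite{BK}, one has to know the size of the Galois cohomology group
$H^1(\cO_S,V)$ in which they lie. By the Euler characteristic formula this amounts
to knowing $H^2(\cO_S,V)$. Jannsen \cite{Ja} conjectured that this group is zero
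for $V=H^i(X_{\overline F},\bbQ_p(n))$, with $X$ smooth and projective, if $n>i+1$
or $2n<i+1$. For $i=0$ and $n>1$ this is a theorem of Soul\'e \cite{So}, and for
$i=n=0$ it is Leopoldt's conjecture. For CM elliptic curves, the finiteness of
$H^2$ is the hypothesis which remains in \cite{Ki1}.

The counterpart in Iwasawa theory is the weak Leopoldt conjecture (see \cite{Gr},
\cite{Ja}, \cite{PR}). It asserts that the second Iwasawa cohomology of $V$ along
the cyclotomic $\bbZ_p$-extension is a torsion module. It is known for Artin
representations \cite{Iw}, and in cases where one has an Euler system (for example
\cite{Ru}, \cite{Ka}, \cite{KLZ}) or can apply automorphy lifting methods (for
example \cite{NT}). All these proofs use special features of $V$. For general $V$
the conjecture would follow from the vanishing of Iwasawa's $\mu$-invariant for
all number fields (compare \cite{CS}), which is known for abelian fields \cite{FW}
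but open in general. For the analogue over function fields see \cite{Ra}.

We work at the prime $(p)$ of the Iwasawa algebra, where the unknown
$\mu$-invariant sits. There, twisting by a character $\chi$ of $p$-power order is a
deformation, and its first order term is the cup product with a class
$a_\chi\in H^1(F,\bbF_p)$. This cup product is a matrix over the local field
$\bbF_p((s))$, and it depends additively on $\chi$. The main point is that the
contribution of a single prime $\frq$ has a pole. The order of the pole measures
how far $\frq$ splits in the cyclotomic tower, and its leading coefficient can be
controlled by Chebotarev's theorem. A typical conductor has prime factors with
poles of many different orders, and this forces the matrix to have maximal rank.

Several ingredients have a history. Cup products are used to measure Iwasawa
modules to first order in \cite{MS} and \cite{LLSWW}. Choosing auxiliary primes so
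that a cup product becomes surjective goes back to Labute \cite{La} and Schmidt
\cite{Sc}. Selmer groups in families of cyclic twists are controlled by Mazur and
Rubin \cite{MR} and by Smith \cite{Sm}, under hypotheses on the residual
representation. Where their results apply, they give finer information over the
ground field than ours. The device of exchanging a prime factor of the conductor
for one of nearly the same size is familiar from \cite{Sm}. What is gained by
passing to the cyclotomic tower is that the conditions on the image disappear, and
that the interaction between different auxiliary primes plays no role.

We do not prove the weak Leopoldt conjecture or Jannsen's conjecture for the
untwisted representation. Our method says nothing about a character which is given
in advance.

The results are stated in Section \ref{main-results}.

\tableofcontents

\section*{Notations}

Throughout, $p$ is a prime and $F$ is a number field, which is assumed to be
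totally imaginary if $p=2$. The letter $S$ denotes a finite set of places of $F$
containing those above $p$ and $\infty$. We write $F_S$ for the maximal extension
unramified outside $S$, put $G_S:=\Gal(F_S/F)$, and let $H^i(\cO_S,-)$ be the
continuous cohomology of $G_S$. This group has $p$-cohomological dimension at most
two, so that $H^2(\cO_S,-)$ is right exact. A \emph{lattice} is a free
$\bbZ_p$-module $T$ of finite rank with a continuous action of some $G_S$. We put
$V:=T\otimes\bbQ_p$. Unadorned tensor products are over $\bbZ_p$.

Let $F_\infty=\bigcup F_n$ be the cyclotomic $\bbZ_p$-extension, with Galois group
$\Gamma$. We fix a topological generator $\gamma_0$ and put
$$
s:=\gamma_0-1,\qquad \Lambda:=\bbZ_p[[\Gamma]]=\bbZ_p[[s]].
$$
The Galois group acts on $\Lambda$ by the tautological character
$\kappa:G_S\to\Gamma\subset\Lambda^\times$. Up to the involution of $\Lambda$, the
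module $H^i(\cO_S,T\otimes\Lambda)$ is the Iwasawa cohomology
$\varprojlim_nH^i(\cO_{F_n,S},T)$. The \emph{weak Leopoldt conjecture} for $T$ says
that
$$
H^2(\cO_S,T\otimes\Lambda)\ \text{ is a torsion $\Lambda$-module.}
$$
This depends only on $V$, and not on $T$ or $S$.

For $r\ge1$ we fix a primitive $p^r$-th root of unity $\zeta$ and put
$$
R:=\bbZ_p[\zeta],\qquad t:=\zeta-1,\qquad e:=p^{r-1}(p-1),
$$
so that $R/p=\bbF_p[t]/t^e$. Let $\cX_r$ be the set of characters
$\chi:\Gal(\overline F/F)\to R^\times$ of order exactly $p^r$, and let $R(\chi)$ be
the associated Galois module. We write $\frf(\chi)$ for the norm of the conductor.
A property holds for \emph{almost all} $\chi\in\cX_r$ if, among the characters with
$\frf(\chi)\le x$, the proportion of those which have the property tends to $1$ as
$x\to\infty$. The homomorphism $a_\chi\in H^1(F,\bbF_p)$ is defined by
\begin{equation*}
\chi(g)\equiv 1+a_\chi(g)\,t \mod t^2 .
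\end{equation*}
This makes sense whenever $\chi^{p^r}=1$, and one has
$a_{\chi\chi'}=a_\chi+a_{\chi'}$.

The \emph{Loewy length} $\ell(M)$ of a finite Galois module $M$ over $\bbF_p$ is the
least length of a filtration with semisimple quotients. If $M$ is a module for a
finite Galois group $G$, then $\ell(M)\le\ell(\bbF_p[G])\le|G|$.

\section{Statement of the main results}\label{main-results}

We collect here the three main theorems and describe the statement on cup products
from which they are derived.

\subsection{The weak Leopoldt conjecture}

\begin{theorem}[see Section \ref{proof-A}]\label{thm-A}
Let $T$ be a lattice and suppose that $e>\ell(T/p)$. Then the weak Leopoldt
conjecture holds for $T\otimes R(\chi)$ for almost all $\chi\in\cX_r$. More
precisely, for almost all $\chi$ the localization
$$
H^2(\cO_S,T\otimes R(\chi)\otimes\Lambda)_{(p)}
$$
is annihilated by $t^{\ell(T/p)}$, where $S$ is any set outside which $T$ and $\chi$
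are unramified. The set of these $\chi$ can be chosen to depend only on $r$ and on
the set of simple constituents of $T/p$.
\end{theorem}

If $p$ is odd and $T/p$ is semisimple, the theorem applies to characters of order
$p$. For arbitrary $T$, let $G$ be the image of the Galois group in
$\mathrm{GL}(T/p)$ and take $e>\ell(\bbF_p[G])$. Then one set of density one works
for all tensor powers of $T$ and of its dual, and for all their subquotients.

\begin{remark}
For odd $p$ one can apply the theorem over $\bbQ$ to the lattice induced from $T$.
By Shapiro's lemma this gives the weak Leopoldt conjecture over $F$ for the twists
of $T$ by almost all \emph{Dirichlet} characters of order $p^r$, for $r$ large. The
same remark applies to Theorem \ref{thm-B}.
\end{remark}

\subsection{Jannsen's conjecture}

Theorem \ref{thm-A} implies that $H^2(\cO_S,V(n)\otimes R(\chi))$ vanishes for all but
finitely many $n$. The exceptions disappear, uniformly in $V$, after a further
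twist by a character of $\Gamma$. We put
$$
d(V):=[F:\bbQ]\dim V-\sum_{v\mid\infty}\dim H^0(F_v,V).
$$

\begin{theorem}[see Section \ref{proof-B}]\label{thm-B}
Let $L/F$ be a finite Galois extension with group $G$, with $\mu_p\subset L$, and
suppose that $e>\ell(\bbF_p[G])$. Then almost all $\chi\in\cX_r$ have the following
property. Let $S$ be a set outside which $L$ and $\chi$ are unramified. For all but
finitely many characters $\varepsilon$ of finite order of $\Gamma$, the character
$\eta:=\chi\varepsilon$, with values in $O:=R[\varepsilon]$, satisfies
\begin{enumerate}
\item $p\cdot H^2(\cO_S,T\otimes O(\eta))=0$,
\item $H^1(\cO_S,T\otimes O(\eta))$ has rank $d(V)$ over $O$,
\item the restriction
$H^1(\cO_S,V\otimes O(\eta^{-1}))\to\bigoplus_{v\mid p}H^1(F_v,V\otimes O(\eta^{-1}))$
is injective,
\end{enumerate}
simultaneously for all lattices $T$ of $G_S$ such that the action on $T/p$ factors
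through $G$.
\end{theorem}

Part (3) is the analogue of Leopoldt's conjecture for $V\otimes O(\eta^{-1})$.

\begin{corollary}\label{cor-varieties}
Let $X$ be a smooth projective variety over $F$. There are infinitely many
characters $\eta$ of $p$-power order, with pairwise different ramification outside
$p$, such that
$$
H^2\bigl(\cO_S,H^i(X^m_{\overline F},\bbQ_p(n))\otimes O(\eta)\bigr)=0
\quad\text{for all $m\ge1$, $i\ge0$ and $n\in\bbZ$.}
$$
Here $S$ consists of the places above $p$ and $\infty$, the places of bad reduction
of $X$, and the places where $\eta$ ramifies.
\end{corollary}

For $n>i+1$ the number $d(V)$ is the order of vanishing at $i+1-n$ which the
conjectural functional equation predicts for the $L$-function. So in this range the
twisted $H^1$ has the dimension required by the conjectures of Beilinson and
Bloch--Kato.

For the fibres of the sheaves $\Sym^k\mathcal{H}(1)$ which carry the Eisenstein
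classes of \cite{Ki2}, characters of order $p$ are usually enough.

\begin{corollary}\label{cor-elliptic}
Let $p\ge5$ and let $E/F$ be an elliptic curve such that the image of the Galois
group on $E[p]$ contains $\SL_2(\bbF_p)$. For almost all characters $\chi$ of order
$p$, the weak Leopoldt conjecture holds for $\Sym^kT_pE(n)\otimes R(\chi)$ for all
$k\ge0$ and all $n\in\bbZ$, and the conclusion of Theorem \ref{thm-B} holds for all
the lattices $\Sym^kT_pE(n)$.
\end{corollary}

\subsection{Selmer groups}

Suppose that for each $v\mid p$ we are given a saturated sublattice
$T_v^+\subset T$ which is stable under the decomposition group. In Section
\ref{selmer-complexes} we recall the associated groups $H^i_f$. Greenberg's
conjecture \cite{Gr} predicts, for critical ordinary motives, that the Iwasawa
module $H^2_f$ is torsion.

\begin{theorem}[see Section \ref{proof-C}]\label{thm-C}
Suppose that $e\ge2$, that $T/p$ is absolutely irreducible, and that
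$$
\sum_{v\mid p}[F_v:\bbQ_p]\operatorname{rank}T_v^+\ \ge\ \sum_{v\mid\infty}\dim H^0(F_v,V).
$$
Then $H^2_f(\cO_S,T\otimes R(\chi)\otimes\Lambda)$ is a torsion $\Lambda$-module for
almost all $\chi\in\cX_r$.
\end{theorem}

For abelian varieties this is Mazur's conjecture \cite{Ma} for almost all twists.

\begin{corollary}\label{cor-mazur}
Let $p$ be odd and let $A/F$ be an abelian variety with good ordinary reduction
above $p$, such that $A[p]$ is absolutely irreducible. For almost all cyclic
extensions $K/F$ of degree $p$, the $p^\infty$-Selmer groups of $A$ over $KF_\infty$
and over $F_\infty$ have the same $\Lambda$-corank, and $A(KF_\infty)/A(F_\infty)$ has
finite rank.
\end{corollary}

\subsection{The strategy of the proof}

To a Galois module $M$ over a finite field $\bbF$ of characteristic $p$ we attach
two vector spaces $\bH^1(M)$ and $\bH^2(M)$ over $\bbF((s))$, by localizing its
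Iwasawa cohomology. All three theorems are consequences of Theorem \ref{key}. It
says that, if $M$ is absolutely irreducible and $\dim\bH^1(M)\ge\dim\bH^2(M)$, then
$$
a_\chi\cup\ :\ \bH^1(M)\longrightarrow\bH^2(M)
$$
is surjective for almost all $\chi$. The spaces are introduced in Section
\ref{localized}. The poles of the cup product are computed in Section \ref{poles},
and the counting argument is given in Section \ref{counting}. Section \ref{proofs}
contains the deduction of the results above.

\section{Iwasawa cohomology at the prime $(p)$}\label{localized}

This section sets up the cohomology groups and recalls their duality. Our
references for Galois cohomology are \cite{NSW} and \cite{Ne}.

\subsection{Selmer complexes}\label{selmer-complexes}

\begin{definition}
A \emph{module with local conditions} is a finitely generated $\bbZ_p$-module $N$
with a continuous action of $G_S$, together with a submodule $N_v^+$ for each
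$v\mid p$, which is stable under the decomposition group and is a direct summand
over $\bbZ_p$. The local conditions are \emph{trivial} if $N_v^+=N$ for all $v$. We
let $H^i_f(\cO_S,N\otimes\Lambda)$ be the cohomology of
$$
\Cone\Bigl(R\Gamma(\cO_S,N\otimes\Lambda)\to
\bigoplus_{v\mid p}R\Gamma(F_v,(N/N_v^+)\otimes\Lambda)\Bigr)[-1]
$$
and define
$$
\bH^i(N):=H^i_f(\cO_S,N\otimes\Lambda)\otimes_\Lambda\Lambda_{(p)}.
$$
\end{definition}

For trivial local conditions one has $H^i_f=H^i$. Only this case is needed for
Theorems \ref{thm-A} and \ref{thm-B}. The module $N\otimes R(\chi)$ carries the
local conditions $N_v^+\otimes R(\chi)$, and likewise for its quotients by powers
of $t$.

\begin{lemma}\label{formal}
\begin{enumerate}
\item The $\Lambda_{(p)}$-modules $\bH^i(N)$ are finitely generated and vanish for
$i\ne1,2$. They do not change when $S$ is enlarged.
\item A short exact sequence of modules, which is also exact on the $N_v^+$,
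induces a long exact sequence. In particular $\bH^2$ is right exact, and
$$
\bH^2(N\otimes R(\chi))/t^j\cong\bH^2(N\otimes R(\chi)/t^j).
$$
\item If $M$ is a vector space over a finite field $\bbF$ of characteristic $p$,
with $\bbF$-linear action and local conditions, then the dimensions over
$\bbF((s))$ satisfy
$$
\dim\bH^1(M)-\dim\bH^2(M)=
\sum_{v\mid p}[F_v:\bbQ_p]\dim_\bbF M_v^+-\sum_{v\mid\infty}\dim_\bbF H^0(F_v,M).
$$
For trivial local conditions this number is non-negative.
\end{enumerate}
\end{lemma}

\begin{proof}
Global and local Iwasawa cohomology groups are finitely generated over $\Lambda$.
No finite place splits completely in $F_\infty$. Hence for every finite place $v$
the local Iwasawa cohomology is zero in degree $0$ and finitely generated over
$\bbZ_p$ in degree $2$. For $v\nmid p$ it is finitely generated over $\bbZ_p$ in all
degrees, and the same holds for the Iwasawa cohomology of the residue field. A
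$\Lambda$-module which is finitely generated over $\bbZ_p$ is killed by a monic
polynomial in $s$, so it vanishes after localization at $(p)$. Together with the
localization sequence this gives (1), and (2) follows. For the isomorphism in (2),
note that $N_v^+\otimes R$ is a direct summand of $N\otimes R$ over $R$, so that the
local conditions are compatible with the kernel, image and cokernel of $t^j$. Part
(3) is the combination of Tate's global and local Euler characteristic formulae.
\end{proof}

\subsection{Twisting and the cup product}

Let $M$ be a module with local conditions which is killed by $p$. Cup product with
a class $a\in H^1(\cO_S,\bbF_p)$ acts on the global and on the local cochains, hence
on $H^\bullet_f(\cO_S,M\otimes\Lambda)$. As $S$ may be enlarged, we get for every
$a\in H^1(F,\bbF_p)$ a linear map
$$
a\cup\ :\ \bH^1(M)\to\bH^2(M),
$$
which depends additively on $a$.

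\begin{lemma}\label{first-order}
Let $e\ge2$ and $\chi\in\cX_r$. If $a_\chi\cup:\bH^1(M)\to\bH^2(M)$ is surjective,
then $t$ annihilates $\bH^2(M\otimes R(\chi))$.
\end{lemma}

\begin{proof}
The module $R(\chi)/t^2$ is $\bbF_p[t]/t^2$, with $g$ acting by $1+a_\chi(g)t$. The
boundary map of
$$
0\to M\xrightarrow{\ t\ }M\otimes R(\chi)/t^2\to M\to0
$$
is therefore the cup product with $a_\chi$, up to sign. If it is surjective, the map
$\bH^2(M)\to\bH^2(M\otimes R(\chi)/t^2)$ is zero. Multiplication by $t$ on the target
factors through this map. By Lemma \ref{formal}, the module
$H:=\bH^2(M\otimes R(\chi))$ thus satisfies $tH=t^2H$. As $t^eH=0$, we get $tH=0$.
\end{proof}

\subsection{Duality}\label{duality}

Let $M$ be defined over a finite field $\bbF$, as in Lemma \ref{formal} (3). We put
$\Omega:=\bbF[[s]]$ and $\cK:=\bbF((s))$, and fix an absolute value on $\cK$. The norm
of a vector or a matrix is the maximum of the absolute values of its entries. Let
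$$
\mathbb{M}:=M\otimes\Lambda,\qquad \mathbb{M}':=\Hom_\Omega(\mathbb{M},\Omega)(1).
$$
These are free $\Omega$-modules. After the choice of a primitive $p$-th root of unity
in $\overline F$, the evaluation pairing
$(\ ,\ ):\mathbb{M}\times\mathbb{M}'\to\Omega(1)$ takes values in $\Omega$. Let
${\mathbb{M}'}_v^+$ be the annihilator of $M_v^+\otimes\Lambda$ for $v\mid p$, and
zero for the other finite places in $S$. We denote by
$H^i_{f^*}(\cO_S,\mathbb{M}')$ the cohomology of
$$
\Cone\Bigl(R\Gamma(\cO_S,\mathbb{M}')\to
\bigoplus_{v\in S,\ v\nmid\infty}R\Gamma(F_v,\mathbb{M}'/{\mathbb{M}'}_v^+)\Bigr)[-1].
$$
Poitou--Tate duality, in the form of \cite[Section 6.3]{Ne}, provides a pairing
$$
\langle\ ,\ \rangle_S:H^2_f(\cO_S,\mathbb{M})\times H^1_{f^*}(\cO_S,\mathbb{M}')\to\Omega
$$
with the following properties.
\begin{itemize}
\item[(a)] It is perfect after tensoring with $\cK$.
\item[(b)] For $S\subset S'$, inflation on $H^2_f$ is adjoint to the natural map
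$H^1_{f^*}(\cO_{S'},\mathbb{M}')\to H^1_{f^*}(\cO_S,\mathbb{M}')$.
\item[(c)] It is compatible with reduction of the coefficients modulo any
$z\in\Omega$. If $v\in S$ is a finite place not above $p$, and if the reduction of
$c$ is the boundary of $b\in H^0(F_v,\mathbb{M}'/z)$, then
$\langle y,c\rangle_S\equiv\pm\inv_v(y\cup b)$ modulo $z$.
\end{itemize}
We put $C(M):=H^1_{f^*}(\cO_S,\mathbb{M}')\otimes_\Omega\cK$. By (a) and (b) there is
a perfect pairing $\langle\ ,\ \rangle:\bH^2(M)\times C(M)\to\cK$, which is
independent of $S$. Because the local groups $H^0$ vanish, one has inclusions
\begin{equation}\label{inclusions}
\bH^1(M)\subset H^1(\cO_S,\mathbb{M}\otimes_\Omega\cK),\qquad
C(M)\subset H^1(\cO_S,\mathbb{M}'\otimes_\Omega\cK).
\end{equation}

\section{The poles of the cup product}\label{poles}

We keep the notation of Section \ref{duality} and fix $S$. We compute the polar
part of the cup product with a character which ramifies at one prime outside $S$,
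and show that these polar parts are non-degenerate.

\subsection{The contribution of one prime}

\begin{proposition}\label{polar-part}
Let $\frq\notin S$ and let $g\in G_S$ be a Frobenius element at $\frq$. Suppose that
$g$ acts trivially on $M$ and on $\mu_p$, and put $z:=\kappa(g)^{-1}-1\in\Omega$. Let
$a\in H^1(\cO_{S\cup\{\frq\}},\bbF_p)$ be ramified at $\frq$. Then there is a
$u\in\bbF_p^\times$ such that
$$
\langle a\cup x,c\rangle\equiv\frac{u}{z}\,\bigl(x(g),c(g)\bigr)\mod\Omega
$$
for all $x\in H^1_f(\cO_S,\mathbb{M})$ and $c\in H^1_{f^*}(\cO_S,\mathbb{M}')$. Here
$x(g)$ and $c(g)$ are the values of representing cocycles on $G_S$.
\end{proposition}

\begin{proof}
As $\frq$ does not split completely in $F_\infty$, we have $z\neq0$. The element
$g-1$ acts on $\mathbb{M}'$ as multiplication by $z$, and on $\mathbb{M}$ as
multiplication by $z$ times a unit. In particular $x(g)$ and $c(g)$ are well defined
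modulo $z$.

Put $S':=S\cup\{\frq\}$. The restriction of the cocycle $zc$ to the decomposition
group at $\frq$ is unramified and has the value $(g-1)c(g)$ at $g$. So it is the
coboundary of $c(g)$. The cocycle $zc$, together with this trivialization, defines
a class $c'\in H^1_{f^*}(\cO_{S'},\mathbb{M}')$ which maps to $zc$. The class
$a\cup x$ lies in $H^2_f(\cO_{S'},\mathbb{M})$, and (b) gives
$$
z\,\langle a\cup x,c\rangle=\langle a\cup x,c'\rangle_{S'}\in\Omega .
$$
Modulo $z$, all components of $c'$ vanish except the trivialization at $\frq$. Thus
the reduction of $c'$ is, up to sign, the boundary of
$c(g)\in H^0(F_\frq,\mathbb{M}'/z)$. By (c),
$$
z\,\langle a\cup x,c\rangle\equiv\pm\inv_\frq\bigl(a\cup x\cup c(g)\bigr)\mod z .
$$
The decomposition group at $\frq$ acts trivially on $\mathbb{M}/z$, on
$\mathbb{M}'/z$ and on $\mu_p$. Hence $x\cup c(g)$ is $(x(g),c(g))$ times the
unramified class $\nu\in H^1(F_\frq,\mu_p)$ which sends $g$ to the chosen root of
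unity. Under local duality the annihilator of $\nu$ in $H^1(F_\frq,\bbF_p)$ consists
of the unramified classes. Therefore $u:=\pm\inv_\frq(a\cup\nu)$ is not zero.
\end{proof}

\subsection{Non-degeneracy}

From here until the end of Section \ref{counting} we assume that $M$ is absolutely
irreducible. Let $L\subset F_S$ be a finite Galois extension of $F$ over which $M$
and $\mu_p$ become trivial. We put $L_\infty:=LF_\infty$ and
$\Delta:=\Gal(F_S/L_\infty)$. This group acts trivially on $\mathbb{M}$ and
$\mathbb{M}'$. By \eqref{inclusions}, elements of $\bH^1(M)$ and of $C(M)$ restrict
to homomorphisms on $\Delta$.

\begin{lemma}\label{non-degenerate}
If $x\in\bH^1(M)$ and $c\in C(M)$ are both non-zero, there is a $\sigma\in\Delta$ with
$(x(\sigma),c(\sigma))\ne0$.
\end{lemma}

\begin{proof}
Choose $\gamma\in\Gal(F_S/L)$ with non-trivial image in $\Gamma$. Its image in
$\Gal(L_\infty/F)$ is central. It acts on $\mathbb{M}$ by the scalar $\kappa(\gamma)$
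and on $\mathbb{M}'$ by $\kappa(\gamma)^{-1}$, and $\kappa(\gamma)$ has infinite order
in $\Omega^\times$. It follows that the cohomology of $\Gal(L_\infty/F)$ with values
in $\mathbb{M}\otimes_\Omega\cK$ or $\mathbb{M}'\otimes_\Omega\cK$ vanishes. By
inflation and restriction, $x$ and $c$ are non-zero on $\Delta$. One has
$x(g\sigma g^{-1})=gx(\sigma)$ for $g\in G_S$, and the same holds for $c$. As
$\mathbb{M}\otimes_\Omega\cK$ and $\mathbb{M}'\otimes_\Omega\cK$ are irreducible, they
are spanned over $\cK$ by $x(\Delta)$ and by $c(\Delta)$ respectively.

Suppose that $(x(\sigma),c(\sigma))=0$ for all $\sigma\in\Delta$. Applying this to
$\sigma$, $\tau$ and $\sigma\tau$, we get
$$
(x(\sigma),c(\tau))+(x(\tau),c(\sigma))=0 .
$$
Replacing $\sigma$ by $\gamma\sigma\gamma^{-1}$ gives
$$
\kappa(\gamma)\,(x(\sigma),c(\tau))+\kappa(\gamma)^{-1}(x(\tau),c(\sigma))=0 .
$$
Since $\kappa(\gamma)^2\ne1$, these two equations imply $(x(\sigma),c(\tau))=0$ for
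all $\sigma,\tau\in\Delta$. This contradicts the first paragraph.
\end{proof}

\begin{remark}
This is the step where the cyclotomic variable makes conditions on the image of $M$
unnecessary. For cohomology with coefficients in $M$ itself, a class can vanish on
the kernel of the representation, and for symplectic $M$ and $x=c$ the function
$(x(\sigma),c(\sigma))$ is identically zero.
\end{remark}

\subsection{Primes with prescribed poles}

Let $h':=\dim\bH^1(M)$ and $h:=\dim\bH^2(M)$, and assume $h'\ge h\ge1$. Choose classes
$x_1,\dots,x_{h'}\in H^1_f(\cO_S,\mathbb{M})$ and
$c_1,\dots,c_h\in H^1_{f^*}(\cO_S,\mathbb{M}')$ which form bases of $\bH^1(M)$ and
$C(M)$, and fix representing cocycles.

\begin{definition}
For $a\in H^1(F,\bbF_p)$ and $g\in G_S$ we define the $h'\times h$ matrices
$$
\Phi(a):=\bigl(\langle a\cup x_\alpha,c_\beta\rangle\bigr)_{\alpha,\beta},\qquad
P(g):=\bigl((x_\alpha(g),c_\beta(g))\bigr)_{\alpha,\beta}.
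$$
\end{definition}

The map $\Phi$ is additive, and the cup product with $a$ is surjective if and only if
$\Phi(a)$ has rank $h$. The map $P$ is continuous and satisfies $\|P(g)\|\le1$.

By Lemma \ref{non-degenerate}, for any two vectors $\xi\in\cK^{h'}$ and
$\xi'\in\cK^h$ of norm one there is a $\sigma\in\Delta$ with
${}^t\xi P(\sigma)\xi'\neq0$. The set of these pairs of vectors is compact. So we
can fix $\sigma_1,\dots,\sigma_w\in\Delta$ and a real number $0<\delta\le1$ such that
\begin{equation}\label{compact}
\max_{1\le i\le w}\bigl|{}^t\xi P(\sigma_i)\xi'\bigr|\ge\delta
\quad\text{whenever }\|\xi\|=\|\xi'\|=1 .
\end{equation}
We also put $\sigma_0:=1$, so that $P(\sigma_0)=0$.

\begin{definition}
Let $\lambda>0$ and $0\le i\le w$. A matrix $Z$ has \emph{type} $(\lambda,i)$ if
$$
\|Z-bP(\sigma_i)\|<\delta\lambda\quad\text{for some $b\in\cK$ with $|b|=\lambda$.}
$$
Let $\cP(\lambda,i)$ be the set of primes $\frq\notin S$ which split completely in $L$
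and are such that $\Phi(a)$ has type $(\lambda,i)$ for every
$a\in H^1(\cO_{S\cup\{\frq\}},\bbF_p)$ which is ramified at $\frq$. We call $\lambda$
\emph{admissible} if each of the sets $\cP(\lambda,0),\dots,\cP(\lambda,w)$ contains a
Chebotarev set, that is, the set of all primes outside $S$ with a given Frobenius
class in some finite Galois subextension of $F_S$.
\end{definition}

\begin{proposition}\label{admissible}
There are arbitrarily large admissible numbers $\lambda$.
\end{proposition}

\begin{proof}
Choose $\gamma$ in a pro-$p$ Sylow subgroup of $\Gal(F_S/L)$, with non-trivial image
in $\Gamma$. Then $\gamma^{p^m}$ tends to $1$ as $m\to\infty$. Put
$\lambda:=|\kappa(\gamma)^{p^m}-1|^{-1}$, where $m$ is so large that $\delta\lambda>1$
and $\|P(\sigma_i\gamma^{p^m})-P(\sigma_i)\|<\delta$ for all $i$. The set
$$
U_i:=\bigl\{g\in\Gal(F_S/L)\ :\ |\kappa(g)-1|=\lambda^{-1},\ \
\|P(g)-P(\sigma_i)\|<\delta\bigr\}
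$$
is open in $G_S$ and contains $\sigma_i\gamma^{p^m}$. Hence the primes which have a
Frobenius element $g\in U_i$ contain a Chebotarev set. For such a prime, Proposition
\ref{polar-part} gives $\|\Phi(a)-bP(g)\|\le1<\delta\lambda$, where $b=u/z$ has
absolute value $\lambda$. So $\Phi(a)$ has type $(\lambda,i)$.
\end{proof}

\section{The cup product with a typical character}\label{counting}

We now add up the contributions of the primes which divide the conductor, starting
with the largest pole.

\subsection{A lemma on matrices}

For a matrix $Y$ over $\cK$ and $\lambda>0$, let $\rho_\lambda(Y)$ be the number of
elementary divisors of $Y$ of absolute value at least $\lambda$. It is also the
smallest rank of a matrix $Y'$ with $\|Y-Y'\|<\lambda$. So $\rho_\lambda(Y)$ is at most
the rank of $Y$. It does not change if a matrix of norm less than $\lambda$ is added
to $Y$, and it does not decrease if $\lambda$ is made smaller.

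\begin{lemma}\label{rank-step}
Let $0<\lambda<\delta^2\lambda'$. Let $Y$ be any $h'\times h$ matrix and put
$\rho:=\rho_{\delta\lambda'}(Y)$. For $0\le i\le w$ let $Z_i$ be a matrix of type
$(\lambda,i)$. Then
$$
\rho_{\delta\lambda}(Y+Z_i)\ge\rho\quad\text{for all $i$.}
$$
If $\rho<h$, the inequality is strict for at least one $i$.
\end{lemma}

\begin{proof}
The first assertion holds because $\|Z_i\|\le\lambda<\delta\lambda'$. Let $\rho<h$. If
$\rho_{\delta\lambda}(Y)>\rho$, we can take $i=0$, since $\|Z_0\|<\delta\lambda$.

Otherwise there are matrices $Q$, $Q'$, invertible over $\Omega$, such that $QYQ'$ is
diagonal, its first $\rho$ diagonal entries have absolute value at least
$\delta\lambda'$, and all other entries have absolute value less than
$\delta\lambda$. By \eqref{compact}, applied to row $\rho+1$ of $Q$ and column
$\rho+1$ of $Q'$, there is an $i$ such that the entry of $QP(\sigma_i)Q'$ in position
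$(\rho+1,\rho+1)$ has absolute value at least $\delta$. Write
$$
Q(Y+Z_i)Q'=\begin{pmatrix}D_{11}&D_{12}\\ D_{21}&D_{22}\end{pmatrix},
$$
with $D_{11}$ of size $\rho\times\rho$. Then $D_{11}$ is invertible, and
$$
\|D_{11}^{-1}\|\le(\delta\lambda')^{-1},\qquad
\|D_{12}\|,\ \|D_{21}\|\le\lambda,\qquad
\|D_{22}\|\ge\delta\lambda .
$$
The blocks $D_{12}$ and $D_{21}$ can therefore be removed by row and column
operations over $\Omega$. This replaces $D_{22}$ by $D_{22}-D_{21}D_{11}^{-1}D_{12}$.
The correction has norm at most $\lambda^2/(\delta\lambda')<\delta\lambda$, so the new
block still has norm at least $\delta\lambda$. It contributes an elementary divisor
of absolute value at least $\delta\lambda$, in addition to the $\rho$ elementary
divisors of $D_{11}$.
\end{proof}

\subsection{Characters ramified at one prime}

Let $\Sigma\subset F^\times$ be the group of elements whose divisor is divisible by
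$p^r$. It is finite modulo $p^r$-th powers. From now on we choose the field $L$ of
Section \ref{poles} so large that it contains $\mu_{p^r}$ and the $p^r$-th roots of
all elements of $\Sigma$. This is possible inside $F_S$.

\begin{lemma}\label{one-prime}
If $\frq\notin S$ splits completely in $L$, there is a character $\chi_\frq\in\cX_r$
which is totally ramified at $\frq$ and unramified at all other places.
\end{lemma}

\begin{proof}
As $\N\frq\equiv1\bmod p^r$, the multiplicative group of the residue field has a
character of order $p^r$. We view it as a character of the group of unit ideles.
If a unit idele becomes a $p^r$-th power in the idele class group, it has the form
$\alpha y^{p^r}$ with $\alpha\in\Sigma$. Since $\alpha$ is a $p^r$-th power in $F_\frq$,
our character vanishes on this idele. So the character is defined on the image of
the unit ideles in the idele class group modulo $p^r$-th powers. This image is open,
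and the character extends to the whole group, with values in $\mu_{p^r}$. Class
field theory gives $\chi_\frq$.
\end{proof}

We fix such a character for each of these primes. We also need the following facts,
proved by Wood \cite[Sections 2 and 3]{Wo} for abelian extensions ordered by
conductor.
\begin{itemize}
\item[(W1)] The number $\mathcal{N}(x)$ of $\chi\in\cX_r$ with $\frf(\chi)\le x$ is
asymptotic to $C\,x(\log x)^{b}$, for some constants $C>0$ and $b$.
\item[(W2)] The restrictions of $\chi\in\cX_r$ to the inertia groups at finitely many
primes $\frq\nmid p$ are asymptotically independent. If $\N\frq\equiv1\bmod p^r$,
each of the $p^r-1$ possible non-trivial restrictions occurs with density
$1/(\N\frq+p^r-1)$.
\end{itemize}

\subsection{Surjectivity for almost all characters}

\begin{theorem}\label{key}
Let $M$ be an absolutely irreducible module over a finite field of characteristic
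$p$, with local conditions such that $\dim\bH^1(M)\ge\dim\bH^2(M)$. Then for every
$r\ge1$ the map
$$
a_\chi\cup\ :\ \bH^1(M)\to\bH^2(M)
$$
is surjective for almost all $\chi\in\cX_r$.
\end{theorem}

\begin{proof}
We may assume $h\ge1$. Call $\chi$ \emph{bad} if $\Phi(a_\chi)$ has rank less than
$h$. Fix an integer $n>h$. By Proposition \ref{admissible} there are admissible
numbers $\lambda_1>\dots>\lambda_n$ with $\lambda_{j+1}<\delta^2\lambda_j$.

\emph{Step 1: packets of primes.} A \emph{packet of level $j$} is a tuple
$(\frq_0,\dots,\frq_w)$ of distinct primes with $\frq_i\in\cP(\lambda_j,i)$, whose norms
differ from each other by a factor of at most $1+1/n$. By Chebotarev's theorem, each
set $\cP(\lambda_j,i)$ contains $\gg y/\log y$ primes with norm in $(y,(1+1/n)y]$, for
all large $y$. So one can form $\gg y/\log y$ packets of every level from the primes
in this interval, using no prime twice. We let $y$ run through the large powers of
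$1+1/n$. This gives pairwise disjoint packets such that, at each level, the sum of
the numbers $1/\N\frq_0$ diverges.

A packet is \emph{active} for $\chi$ if $\chi$ is totally ramified at one of its
primes and unramified at the others. By (W2), this happens with density
$\gg1/\N\frq_0$, and these events are independent for disjoint packets. Hence we can
select a finite ordered list of our packets at each level such that the set
$$
\cX':=\{\chi\in\cX_r\ :\ \text{each of the $n$ lists contains a packet which is active
for $\chi$}\}
$$
has density at least $1-1/n$.

\emph{Step 2: exchanging primes.} Let $\chi\in\cX'$, and let
$(\frq_{j,0},\dots,\frq_{j,w})$ be the first active packet in the list of level $j$.
There is a unique way to write
\begin{equation}\label{decomposition}
\chi=\chi'\prod_{j=1}^n\chi_{\frq_{j,i_j}}^{\,u_j},\qquad
0\le i_j\le w,\quad u_j\in(\bbZ/p^r\bbZ)^\times,
\end{equation}
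with $\chi'$ unramified at all the primes $\frq_{j,i}$. The \emph{class} of $\chi$
consists of the $(w+1)^n$ characters which are obtained from \eqref{decomposition} by
varying $(i_1,\dots,i_n)$ and keeping $\chi'$ and the $u_j$. All of them lie in
$\cX_r$ and have the same active packets as $\chi$. So the classes form a partition of
$\cX'$. Within a class, the values of $\frf$ differ by a factor of at most
$(1+1/n)^n<3$.

\emph{Step 3: the bad characters in a class.} Fix a class. Put
$Y_0:=\Phi(a_{\chi'})$ and
$$
Y_j:=Y_{j-1}+Z_{j,i_j},\qquad\text{where}\quad
Z_{j,i}:=\Phi\bigl(u_j\,a_{\chi_{\frq_{j,i}}}\bigr).
$$
The matrix $Z_{j,i}$ has type $(\lambda_j,i)$, and $Y_n=\Phi(a_\chi)$ by additivity. We
need no information about $Y_0$. The number $\rho_j:=\rho_{\delta\lambda_j}(Y_j)$ depends
only on $i_1,\dots,i_j$. By Lemma \ref{rank-step} the sequence
$\rho_1,\dots,\rho_n$ is non-decreasing. Moreover, for $1\le j<n$ and each
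$(i_1,\dots,i_j)$ we can mark one value of $i_{j+1}$ such that, for this value,
$\rho_{j+1}\ge\min(\rho_j+1,h)$. If $\chi$ is bad, then $\rho_n<h$, so fewer than $h$
of the indices $i_2,\dots,i_n$ take their marked value. The proportion of bad
characters in the class is therefore at most
$$
\beta_n:=\sum_{m<h}\binom{n-1}{m}\Bigl(\frac1{w+1}\Bigr)^{m}
\Bigl(\frac{w}{w+1}\Bigr)^{n-1-m}.
$$

\emph{Step 4: conclusion.} A class which contains a character with $\frf(\chi)\le x$
consists of characters with $\frf(\chi)\le3x$. So $\cX'$ contains at most
$\beta_n\mathcal{N}(3x)$ bad characters with $\frf(\chi)\le x$. By (W1) and Step 1, the
bad characters have upper density at most $1/n+3\beta_n$. As $h$ and $w$ do not
depend on $n$, this bound tends to zero for $n\to\infty$.
\end{proof}

\section{Proofs of the main results}\label{proofs}

It remains to pass from simple modules to lattices, and from Iwasawa cohomology to
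its specializations.

\subsection{Proof of Theorem \ref{thm-A}}\label{proof-A}

In this and the next subsection all local conditions are trivial. Let $M$ be a
simple Galois module over $\bbF_p$. We say that $\chi$ is \emph{good for $M$} if
$a_\chi\cup:\bH^1(M)\to\bH^2(M)$ is surjective. For a suitable finite field $\bbF$ the
module $M\otimes\bbF$ is a direct sum of absolutely irreducible modules, and
$\bH^i(M\otimes\bbF)=\bH^i(M)\otimes\bbF$. By Lemma \ref{formal} (3) and Theorem
\ref{key}, almost all $\chi$ are good for $M$.

Let $N$ be a finite Galois module over $\bbF_p$, and let $\chi$ be good for all its
simple constituents. For $e\ge2$, Lemma \ref{first-order} shows that $t$ annihilates
$\bH^2(N'\otimes R(\chi))$ for each semisimple subquotient $N'$ of $N$. By right
exactness,
\begin{equation}\label{loewy}
t^{\ell(N)}\,\bH^2(N\otimes R(\chi))=0 .
\end{equation}
Now let $T\neq0$ be a lattice with $\ell:=\ell(T/p)<e$, so that $e\ge2$. Let $\chi$ be
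good for the constituents of $T/p$, and put $H:=\bH^2(T\otimes R(\chi))$. Then
$H/t^eH=\bH^2(T/p\otimes R(\chi))$, and \eqref{loewy} gives
$$
t^\ell H\subset t^eH\subset t\cdot t^\ell H .
$$
The module $H$ is finitely generated over the discrete valuation ring
$R\otimes\Lambda_{(p)}$, which has the uniformizer $t$. Nakayama's lemma gives
$t^\ell H=0$. In particular $H^2(\cO_S,T\otimes R(\chi)\otimes\Lambda)$ has rank zero
over $\Lambda$. \qed

\subsection{Proof of Theorem \ref{thm-B}}\label{proof-B}

Put $\ell:=\ell(\bbF_p[G])$, and let $\chi$ be good for all simple
$\bbF_p[G]$-modules. This holds for almost all $\chi$. The module
$$
W:=H^2(\cO_S,\bbF_p[G]\otimes R(\chi)\otimes\Lambda)
$$
is finitely generated over $\bbF_p[[s]]$, and $t^\ell W$ is a torsion module by
\eqref{loewy}. So there is an $m$ with $s^mt^\ell W=0$. Normalize the valuation so
that $p$ has valuation $1$. Since $\ell<e$, the element
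$$
\varpi:=(\varepsilon(\gamma_0)-1)^m\,t^\ell\in O
$$
has valuation less than $1$ for all but finitely many $\varepsilon$. This condition
does not involve $T$.

Let $T$ be as in the theorem and put $H:=H^2(\cO_S,T\otimes O(\eta))$. The module $T/p$
is a quotient of a free $\bbF_p[G]$-module, and $\varepsilon$ induces a Galois
equivariant surjection $R(\chi)\otimes\Lambda\to O(\eta)$. By right exactness, $H/pH$ is
a quotient of a direct sum of copies of $W$. Hence
$\varpi H\subset pH=(p/\varpi)\,\varpi H$. Nakayama's lemma gives $\varpi H=0$, and
this proves (1).

For each finite place $v\in S$ choose an element $g_v$ of the decomposition group
which is trivial on $L$, satisfies $\chi(g_v)=1$, and has non-trivial image in
$\Gamma$. After discarding finitely many further $\varepsilon$, we may assume that all
$\varepsilon(g_v)-1$ have valuation less than $1$. The eigenvalues of $g_v$ on $V$ are
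congruent to $1$ modulo $p$. Hence $H^0(F_v,V\otimes O(\eta^{\pm1}))=0$. The same
applies to the Tate dual $V^\vee(1)$, because $\mu_p\subset L$.

In particular $H^0(\cO_S,V\otimes O(\eta))=0$, and (2) follows from (1) and the global
Euler characteristic formula. By local duality and the local Euler characteristic
formula, we also get $H^1(F_v,V\otimes O(\eta^{-1}))=0$ for all $v\in S$ not above $p$.
So the kernel of the map in (3) consists of the classes which vanish at all places
in $S$. By Poitou--Tate duality it is dual to a subspace of
$H^2(\cO_S,V^\vee(1)\otimes O(\eta))$, which is zero by (1). \qed

\begin{proof}[Proof of Corollary \ref{cor-varieties}]
Let $T$ be $\bigoplus_iH^i(X_{\overline F},\bbZ_p)$ modulo torsion, and let $L$ be the
splitting field of $T/p$ and $\mu_p$. By the K\"unneth formula,
$H^i(X^m_{\overline F},\bbQ_p(n))$ is a direct summand of $V^{\otimes m}(n)$. Apply
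Theorem \ref{thm-B} to the lattices $T^{\otimes m}(n)$, for any $r$ with $e>[L:F]$.
Only finitely many $\chi\in\cX_r$ are unramified outside a given finite set, and
$\varepsilon$ is unramified outside $p$. So infinitely many sets of ramified places
occur.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-elliptic}]
Take $L=F(E[p])$, which contains $\mu_p$. The indecomposable projective modules of
$\SL_2(\bbF_p)$ in characteristic $p$ have Loewy length at most $3$
\cite[Section 7]{Al}. As $\SL_2(\bbF_p)$ is normal in $G$ of index prime to $p$, the
radical of its group algebra generates the radical of $\bbF_p[G]$. Hence
$\ell(\bbF_p[G])\le3<p-1$, and Theorems \ref{thm-A} and \ref{thm-B} apply with $r=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-C}}\label{proof-C}

Let $M:=T/p$, with the local conditions $T_v^+/p$. As $p$ is odd or $F$ is totally
imaginary, one has $\dim H^0(F_v,M)=\dim H^0(F_v,V)$ for $v\mid\infty$. By Lemma
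\ref{formal} (3), the hypothesis says that $\dim\bH^1(M)\ge\dim\bH^2(M)$. Put
$H:=\bH^2(T\otimes R(\chi))$. For almost all $\chi$, Theorem \ref{key} and Lemma
\ref{first-order} show that $t$ annihilates $H/t^eH=\bH^2(M\otimes R(\chi))$. Since
$e\ge2$, Nakayama's lemma gives $tH=0$. \qed

\begin{proof}[Proof of Corollary \ref{cor-mazur}]
Let $T$ be the Tate module of the dual abelian variety, and let $T_v^+$ be the Tate
module of its formal group at $v$. Both sides of the inequality in Theorem
\ref{thm-C} equal $[F:\bbQ]\dim A$. Let $\chi\in\cX_1$ satisfy the conclusion of that
theorem, and suppose that the field $K$ cut out by $\chi$ is not contained in
$F_\infty$. Up to isogeny, the Weil restriction of $A_K$ to $F$ is $A\times A_\chi$,
where $A_\chi$ has the Tate module $T_pA\otimes R(\chi^{-1})$. By Poitou--Tate duality
and the description of the Selmer group by ordinary local conditions (see \cite{Gr}
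and \cite[Section 9.6]{Ne}), the $\Lambda$-corank of the Selmer group of $A_\chi$ over
$F_\infty$ is the rank of $H^2_f(\cO_S,T\otimes R(\chi)\otimes\Lambda)$, which is zero.
This gives the equality of the coranks. A cotorsion Selmer group has a maximal
divisible subgroup of finite $\bbZ_p$-corank, which bounds the ranks of the groups
$A_\chi(F_n)$. So $A_\chi(F_\infty)$ has finite rank, and so does
$A(KF_\infty)/A(F_\infty)$.
\end{proof}

\begin{thebibliography}{LLSWW}

\bibitem[Al]{Al} J.~L. Alperin, \emph{Local representation theory}, Cambridge Stud.
Adv. Math. 11, Cambridge University Press, 1986.

\bibitem[BK]{BK} S.~Bloch and K.~Kato, \emph{$L$-functions and Tamagawa numbers of
motives}, The Grothendieck Festschrift I, Progr. Math. 86, Birkh\"auser, 1990,
333--400.

\bibitem[CS]{CS} J.~Coates and R.~Sujatha, \emph{Fine Selmer groups of elliptic
curves over $p$-adic Lie extensions}, Math. Ann. 331 (2005), 809--839.

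\bibitem[FW]{FW} B.~Ferrero and L.~Washington, \emph{The Iwasawa invariant $\mu_p$
vanishes for abelian number fields}, Ann. of Math. 109 (1979), 377--395.

\bibitem[Gr]{Gr} R.~Greenberg, \emph{Iwasawa theory for $p$-adic representations},
Adv. Stud. Pure Math. 17 (1989), 97--137.

\bibitem[Iw]{Iw} K.~Iwasawa, \emph{On $\bbZ_l$-extensions of algebraic number
fields}, Ann. of Math. 98 (1973), 246--326.

\bibitem[Ja]{Ja} U.~Jannsen, \emph{On the $\ell$-adic cohomology of varieties over
number fields and its Galois cohomology}, Galois groups over $\bbQ$, MSRI Publ. 16,
Springer, 1989, 315--360.

\bibitem[Ka]{Ka} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of
modular forms}, Ast\'erisque 295 (2004), 117--290.

\bibitem[Ki1]{Ki1} G.~Kings, \emph{The Tamagawa number conjecture for CM elliptic
curves}, Invent. Math. 143 (2001), 571--627.

\bibitem[Ki2]{Ki2} G.~Kings, \emph{Eisenstein classes, elliptic Soul\'e elements and
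the $\ell$-adic elliptic polylogarithm}, The Bloch--Kato conjecture for the Riemann
zeta function, London Math. Soc. Lecture Note Ser. 418, Cambridge University Press,
2015.

\bibitem[KLZ]{KLZ} G.~Kings, D.~Loeffler and S.~L. Zerbes, \emph{Rankin--Eisenstein
classes and explicit reciprocity laws}, Camb. J. Math. 5 (2017), 1--122.

\bibitem[La]{La} J.~Labute, \emph{Mild pro-$p$-groups and Galois groups of
$p$-extensions of $\bbQ$}, J. Reine Angew. Math. 596 (2006), 155--182.

\bibitem[LLSWW]{LLSWW} Y.~H.~J. Lam, Y.~Liu, R.~Sharifi, P.~Wake and J.~Wang,
\emph{Generalized Bockstein maps and Massey products}, Forum Math. Sigma 11 (2023).

\bibitem[Ma]{Ma} B.~Mazur, \emph{Rational points of abelian varieties with values in
towers of number fields}, Invent. Math. 18 (1972), 183--266.

\bibitem[MR]{MR} B.~Mazur and K.~Rubin, \emph{Diophantine stability} (with an appendix
by M.~Larsen), Amer. J. Math. 140 (2018), 571--616.

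\bibitem[MS]{MS} W.~McCallum and R.~Sharifi, \emph{A cup product in the Galois
cohomology of number fields}, Duke Math. J. 120 (2003), 269--310.

\bibitem[Ne]{Ne} J.~Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).

\bibitem[NSW]{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of number
fields}, 2nd ed., Springer, 2008.

\bibitem[NT]{NT} J.~Newton and J.~Thorne, \emph{Adjoint Selmer groups of automorphic
Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023), 1919--1967.

\bibitem[PR]{PR} B.~Perrin-Riou, \emph{Fonctions $L$ $p$-adiques des
repr\'esentations $p$-adiques}, Ast\'erisque 229 (1995).

\bibitem[Ra]{Ra} A.~Ray, \emph{Greenberg's $\mu=0$ conjecture for lisse sheaves over
global function fields}, arXiv:2607.10728.

\bibitem[Ru]{Ru} K.~Rubin, \emph{The ``main conjectures'' of Iwasawa theory for
imaginary quadratic fields}, Invent. Math. 103 (1991), 25--68.

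\bibitem[Sc]{Sc} A.~Schmidt, \emph{Rings of integers of type $K(\pi,1)$}, Doc. Math.
12 (2007), 441--471.

\bibitem[Sm]{Sm} A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in
degree $\ell$ twist families I, II}, arXiv:2207.05674 and arXiv:2207.05143.

\bibitem[So]{So} C.~Soul\'e, \emph{$K$-th\'eorie des anneaux d'entiers de corps de
nombres et cohomologie \'etale}, Invent. Math. 55 (1979), 251--295.

\bibitem[Wo]{Wo} M.~M. Wood, \emph{On the probabilities of local behaviors in abelian
field extensions}, Compos. Math. 146 (2010), 102--128.

\end{thebibliography}

\end{document}
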